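\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{observation}{Observation}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\SC}{\textsc{Space Cover}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\spn}[1]{\langle #1\rangle}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Ev}{Ev}

\title{Covering Vectors by Spaces in\\ Proper Minor-Closed Classes of Binary Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
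A minor-closed class of binary matroids is proper if it omits some binary matroid. Regular matroids lie in such a class, and so do bounded-rank perturbations of graphic matroids and their duals. In these cases one can decide in fixed-parameter time whether a set of terminals is spanned by at most $k$ other elements. This is the \SC{} problem, which contains \textsc{Steiner Tree} and \textsc{Multiway Cut}.

We prove that \SC{} is fixed-parameter tractable, parameterized by $k$, on every proper minor-closed class of binary matroids. This answers a question of Fomin, Golovach, Lokshtanov, Saurabh and Zehavi. The only remaining minor-closed class is that of all binary matroids, where the problem is W[1]-hard. The algorithm is deterministic, accepts any matrix representation, and does not use the structure theorem for matroid minors.

We also show that, on every such class, a shortest circuit can be found in randomized polynomial time. This proves the randomized form of a conjecture of Geelen, Gerards and Whittle.
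\end{abstract}

\section{Introduction}

Many optimization problems that are hard on binary matroids become tractable on the cycles or the cuts of a graph. The Matroid Minors Project of Geelen, Gerards and Whittle~\cite{GGW} suggests that this tractability should survive whenever a fixed minor is excluded. In their theory, the basic pieces of such matroids are the \emph{$r$-rank perturbed graphic matroids} and their duals. The former are represented by $I+P$, where $I$ is the incidence matrix of a graph and $P$ has rank at most $r$. Algorithms have accordingly been designed for these pieces~\cite{FGLSZ,GK}. In this paper we work with the excluded minor directly.

\medskip\noindent\textbf{Our results.} We study the following problem.

\medskip\noindent\fbox{\begin{minipage}{0.96\textwidth}
\SC\\
\textbf{Input:} An $n\times m$ matrix over $\F$ representing a matroid $M$, a set $T\subseteq E(M)$ of terminals, and an integer $k$.\\
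\textbf{Question:} Do some at most $k$ elements of $E(M)\setminus T$ span $T$?
\end{minipage}}

\medskip
Fomin, Golovach, Lokshtanov, Saurabh and Zehavi~\cite{FGLSZ} proved that \SC{} is fixed-parameter tractable (FPT) on bounded-rank perturbations of graphic matroids and on their duals. They asked whether the same holds for every proper minor-closed class of binary matroids, a question also raised in~\cite{FGLS}.
\begin{itemize}
\item Our main result (Theorem~\ref{thm:main}) is that it does. For every fixed $d$, \SC{} is FPT parameterized by $k$ on binary matroids with no $\PG(d-1,2)$ minor. This completes the classification of minor-closed classes of binary matroids (Corollary~\ref{cor:main}). For perturbed matroids, it also removes the assumption of~\cite{FGLSZ} that the decomposition $I+P$ is given.
\item Our second result (Theorem~\ref{thm:girth}) concerns \textsc{Matroid Girth}, the problem of finding a shortest circuit, which reduces to \SC{} with one terminal. On the same classes it is solvable in randomized polynomial time.
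\end{itemize}

\noindent\textbf{Previous work.}
On general binary matroids, \SC{} is W[1]-hard even with one terminal~\cite{DFVW}. It is FPT on graphic matroids by the method of Dreyfus and Wagner~\cite{DW}, and on cographic matroids by a result of Xiao and Nagamochi~\cite{XN}. On regular matroids it is solvable in time $2^{O(k)}(n+m)^{O(1)}$~\cite{FGLS}. The algorithms of~\cite{FGLSZ} take time $k^{O(k)}(n+m)^{O(1)}$ on $r$-rank perturbed graphic matroids for fixed $r$, and time $f(r,k)(n+m)^{O(1)}$ on their duals. The same paper shows that the primal problem is W[1]-hard parameterized by $r+k+|T|$, and NP-complete for $r\le2$ and $|T|\le 2$.

\textsc{Matroid Girth} is NP-hard on binary matroids~\cite{Vardy}. Geelen, Gerards and Whittle~\cite{GGW} conjectured that it is solvable in polynomial time on every proper minor-closed class. Geelen and Kapadia~\cite{GK} gave randomized algorithms for perturbed graphic matroids and their duals, and Cong, Xu and Zhao~\cite{CXZ} derandomized the dual case. Chandrasekaran, Chekuri and Zhu~\cite{CCZ} showed that random deletion finds shortest circuits in regular matroids, and Streit~\cite{Streit} obtained asymptotically optimal bounds on the number of their near-minimum circuits. It is asked in~\cite{CCZ} whether random deletion works on every proper minor-closed class. The algorithm of Theorem~\ref{thm:girth} is random deletion.

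\section{Overview of Algorithmic Theorems}

\subsection{Space Cover}

\begin{theorem}\label{thm:main}
For every $d\ge2$ there are a constant $c_d$ and a computable function $f_d$ such that \SC{} is solvable deterministically in time $f_d(k)\,(n+m)^{c_d}$ on instances in which $M\setminus T$ has no $\PG(d-1,2)$ minor.
\end{theorem}

Every binary matroid is a minor of some binary projective geometry. Together with~\cite{DFVW}, this gives a dichotomy.

\begin{corollary}\label{cor:main}
Let $\mathcal M$ be a minor-closed class of binary matroids. Parameterized by $k$, \SC{} on $\mathcal M$ is FPT if $\mathcal M$ is proper, and W[1]-hard otherwise.
\end{corollary}

By Observation~\ref{obs:pert} below and the W[1]-hardness result of~\cite{FGLSZ}, no algorithm runs in time $f(d,k)(n+m)^{O(1)}$ unless FPT${}={}$W[1]. So the dependence of the exponent on $d$ is necessary.

It helps to recall why the graphic case is easy. A minimal solution $F$ is a forest, and it can be split recursively into parts that meet the rest of $F$ in few vertices. The contribution of such a part to the terminals has few possible values, so dynamic programming applies. In a general matroid there are no vertices, and we need another source of candidate values. We obtain it in three steps.

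First, we call a vector \emph{heavy} if it has many essentially different representations as a short sum of elements. In a graph, the sum of two vertices joined by many disjoint short paths is heavy. A bounded set of heavy vectors appears as a minor of $M$, and we deduce that there are only polynomially many heavy vectors (Section~\ref{sec:heavy}).

Second, we use this bound to describe \emph{all} short representations of a given vector compactly. We compute the description by contracting a basis and restoring its elements one at a time, compressing after each step (Section~\ref{sec:compress}). This lets us build a list of heavy vectors and a list of subspaces, one of which contains the closure of any few relevant heavy vectors (Section~\ref{sec:collect}). Closure here refers to modular flats.

Third, we prove that $F$ can be split recursively so that the contribution of each part lies in the closure of the terminals and a constant number of listed vectors (Section~\ref{sec:decomp}). Graphs reappear only in this analysis. A large modular flat has a three-dimensional quotient that misses a point, and a theorem of Seymour then shows that everything attached to the flat is graphic up to small separations.

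\subsection{Girth}

\begin{theorem}\label{thm:girth}
For every proper minor-closed class $\mathcal M$ of binary matroids, there is a randomized polynomial-time algorithm that, given a representation of $M\in\mathcal M$, finds a shortest circuit of $M$ (if $M$ has a circuit) with probability at least $1/2$.
\end{theorem}

A union of $j$ nearly shortest circuits has nullity $O(j^2)$, so their Venn diagram has $O(j^4)$ cells. Hence these circuits form a family of bounded VC-dimension and polynomial size. The proof is in Section~\ref{sec:girth} and is independent of Theorem~\ref{thm:main}.

\section{Preliminaries}

We follow Oxley~\cite{Oxley} for matroid terminology. The integer $d\ge2$ is fixed throughout. The letter $f$ denotes a computable function that may depend on $d$ and may change between occurrences.

\paragraph{Sets and Vectors.}
We write $[\ell]=\{1,\dots,\ell\}$. A \emph{tree on} a set $S$ is a rooted binary tree with leaf set $S$. Its \emph{parts} are the sets of leaves below its nodes, including $S$ and the singletons. All vector spaces are finite and over $\F$. The span and the sum of a set $X$ of vectors are $\spn X$ and $\sigma(X)$. For any finite set $B$, let $\Ev(B)$ be the space of even subsets of $B$ under symmetric difference. The edges of a simple graph $G$ are vectors of $\Ev(V(G))$.

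\paragraph{Matroids.}
Let $A$ be a subspace. A nonempty set $D$ of vectors is a \emph{circuit modulo $A$} if $\sigma(D)\in A$ and no nonempty proper subset of $D$ has its sum in $A$. The \emph{components of $P$ modulo $A$} are the components of the matroid on $P$ with these circuits. We use three elementary facts, the third of which follows from the second.
\begin{itemize}
\item[(P1)] A set with sum in $A$ is a disjoint union of circuits modulo $A$.
\item[(P2)] If $P_1,P_2,\dots$ are the components of $P$ modulo $A$, $u_i\in\spn{P_i}$ and $\sum_i u_i\in A$, then every $u_i$ lies in $A$.
\item[(P3)] Let $A'\subseteq A$ be a subspace, and let $D_1,\dots,D_p$ be circuits modulo $A$ in distinct components of $P$ modulo $A$. If the vectors $\sigma(D_i)$ have their sum in $A'$ and no nonempty proper subfamily does, then $\bigcup_i D_i$ is a circuit modulo $A'$.
\end{itemize}

A set $E$ of vectors is \emph{thin} if its matroid has no $\PG(d-1,2)$ minor. If $E$ is thin, then so are its subsets, $E\cup\{0\}$, and its image modulo $\spn X$ for any $X\subseteq E$. The next statement is the binary case of the Growth Rate Theorem.

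\begin{proposition}[\cite{GKW}]\label{prop:growth}
There is $\kappa=\kappa(d)$ such that a thin subset of a space of dimension $s\ge1$ has at most $\kappa s^2$ vectors.
\end{proposition}

\begin{proposition}[Seymour~\cite{Seymour}]\label{prop:triples}
If three distinct elements of a $3$-connected, internally $4$-connected binary matroid lie in no common circuit, then they form a cocircuit or the matroid is graphic.
\end{proposition}

The following well-known fact places the classes of~\cite{FGLSZ} within Theorem~\ref{thm:main}.

\begin{observation}\label{obs:pert}
The $r$-rank perturbed graphic matroids and their duals have no $\PG(s-1,2)$ minor, for some $s=O(r+1)$.
\end{observation}
\begin{proof}
The row spaces of $I$ and $I+P$ intersect in a subspace of codimension at most $r$ in each. This relation is preserved by orthogonal complements and coordinate projections, and hence by duality and minors. So a simple minor of rank $s$ has at most $2^r\cdot O((s+r)^2)$ elements, while $\PG(s-1,2)$ has $2^s-1$.
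\end{proof}

\paragraph{Sunflowers and Treewidth.}
A \emph{sunflower} with \emph{kernel} $J$ is a family of sets any two of which intersect exactly in $J$. Its \emph{petals} are its sets with $J$ removed.

\begin{proposition}[F\"uredi~\cite{Furedi}]\label{prop:furedi}
For $s>\ell\ge1$ there is a computable $\varepsilon>0$ such that every family $\mathcal G$ of $\ell$-sets has a subfamily $\mathcal G^*$ of size at least $\varepsilon|\mathcal G|$ with the following property. For each $S\in\mathcal G^*$, the family $\mathcal I(S)=\{S\cap S':S'\in\mathcal G^*\setminus\{S\}\}$ is closed under intersection, and each of its members is the kernel of a sunflower of $s$ sets in $\mathcal G^*$.
\end{proposition}

\begin{proposition}[Robertson and Seymour~\cite{RS}]\label{prop:grid}
For every planar graph $\Theta$ of maximum degree at most three, the graphs containing no subdivision of $\Theta$ have bounded treewidth.
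\end{proposition}

\section{FPT on Proper Minor-Closed Classes}

In this section we prove Theorem~\ref{thm:main}, assuming a structural lemma that is proved in Section~\ref{sec:decomp}.

\subsection{Bounding the Terminals and Describing Solutions}\label{sec:closed}

Let $E\subseteq\F^n$ be the set of vectors that occur as non-terminal columns. It is thin and has at most $m$ vectors. From now on, $T$ denotes the \emph{span} of the terminals. We may assume that $E\neq\emptyset$ and $1\le\dim T\le k$, since otherwise the answer is immediate.

A minimal solution $F$ is a basis of the space $U=\spn F\supseteq T$. For $S\subseteq F$, let $\pi_S:U\to\spn S$ be the linear map that fixes $S$ and sends $F\setminus S$ to $0$.

\begin{definition}
Let $N$ be a set with $F\subseteq N\subseteq U\setminus\{0\}$. A subspace $A\subseteq U$ is \emph{closed} (with respect to $N$) if $\sigma(D)\in N\cup\{0\}$ for every circuit $D\subseteq N$ modulo $A$.
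\end{definition}

This is Brylawski's short-circuit description of modular flats~\cite{Brylawski}. The spaces $\{0\}$ and $U$ are closed. If $A$ and $A'$ are closed, then so is $A\cap A'$. To see this, partition a circuit modulo $A\cap A'$ into circuits modulo $A$. If there is one piece, we are done. Otherwise the sums of the pieces lie in $N$, and they are either two equal vectors or form a circuit modulo $A'$. Hence every $X\subseteq U$ lies in a smallest closed subspace $\cl(X)$.

\begin{lemma}\label{lem:decomp}
There is $c=c(d)$ with the following property. Let $F$ be a basis of a space $U\neq\{0\}$, let $N$ be thin with $F\subseteq N\subseteq U\setminus\{0\}$, and let $T\subseteq U$ be a subspace. Then there is a tree on $F$ such that every part $S$ satisfies $\pi_S(T)\subseteq\cl(T\cup X)$ for some $X\subseteq N$ with $|X|\le c$.
\end{lemma}

Our task is now to list such closures, for a suitable $N$, without knowing $F$.

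\subsection{Heavy Vectors}\label{sec:heavy}

In this subsection and the next, $E$ is any nonempty thin set of at most $m$ vectors in $\F^n$.

For $\ell\geq1$, an \emph{$\ell$-word for $v$} is a sequence $x=(x_1,\dots,x_\ell)\in E^\ell$ with sum $v$. Write $x_I=\sum_{i\in I}x_i$. The \emph{inner sums} of $x$ are the vectors $x_I$ with $\emptyset\ne I\subsetneq[\ell]$. Two $\ell$-words $x,y$ are \emph{apart} if $x_I\ne y_I$ for all such $I$.

\begin{definition}
A vector $v$ is \emph{$(L,q)$-heavy} if, for some $\ell\le L$, there is a list of $q$ pairwise apart $\ell$-words for $v$.
\end{definition}

A $1$-word is apart from itself, so every vector of $E$ is $(L,q)$-heavy for all $L$ and $q$. In a list of pairwise apart words, an equation $x_I=z$ for an inner sum holds at most once. This gives the following.

\begin{observation}\label{obs:avoid}
If $v$ is $(L,q)$-heavy and $Z$ is a set of vectors with $2^L|Z|<q$, then $v$ has a word of length at most $L$ with no inner sum in $Z$.
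\end{observation}

Put $q(L,s)=2^{L+s(L+1)}+1$ and $q^*(L)=q(L,(L+1)2^d)$.

\begin{lemma}\label{lem:realize}
Every set $X$ of at most $s$ vectors that are $(L,q(L,s))$-heavy is thin.
\end{lemma}
\begin{proof}
Using Observation~\ref{obs:avoid}, choose a word for each vector of $X$ in turn, with no inner sum in the span of $X$ and the entries of the earlier words. Let $C$ consist of all entries except the last one of each word. No nonempty selection of these entries has its sum in $\spn X$, as we see by considering the last word involved. Thus $\spn X$ embeds in $\F^n/\spn C$. In this quotient each vector of $X$ equals the last entry of its word. So the matroid of $X$ is a minor of that of $E$.
\end{proof}

\begin{lemma}\label{lem:count}
There are at most $f(L)\,m^d$ vectors that are $(L,q^*(L))$-heavy.
\end{lemma}
\begin{proof}
Give the $i$th vector of $E$ weight $2^{m+1}+2^i$. Distinct subsets have distinct weights, and smaller subsets are lighter. For $v\in\spn E$, let $\Gamma(v)$ be the lightest subset of $E$ with sum $v$. It is linearly independent, and
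\begin{equation}\label{eq:geo}
D=\Gamma(\sigma(D))\quad\text{for every }D\subseteq\Gamma(v),
\end{equation}
since otherwise $(\Gamma(v)\setminus D)\mathbin\triangle\Gamma(\sigma(D))$ would be lighter than $\Gamma(v)$.

If $v\neq0$ is heavy, then $1\le|\Gamma(v)|\le L$. Fix $\ell\le L$ and let $\mathcal G$ consist of the sets $\Gamma(v)$ of size $\ell$ with $v$ heavy. Apply Proposition~\ref{prop:furedi} with $s=2^{\ell2^d}+1$. For each $S\in\mathcal G^*$, choose a minimal set $X\subseteq S$ that lies in no other member of $\mathcal G^*$. It suffices to show that always $|X|<d$, because $X$ determines $S$.

Suppose that $X$ has a subset $X_0$ of size $d$. By minimality, each $x\in X_0$ has a set $J_x\in\mathcal I(S)$ with $J_x\cap X=X\setminus\{x\}$. Intersecting these, we obtain for every $Y\subsetneq X_0$ a set $J_Y\in\mathcal I(S)$ with $J_Y\cap X_0=Y$.

Put $S_{X_0}=S$. For the other sets $Y$ in turn, we choose $S_Y$ from a sunflower of $s$ sets with kernel $J_Y$. Let $Z$ be the span of the sets chosen so far, so $|Z|<s$. By~\eqref{eq:geo}, a subset of a petal with sum $z$ equals $\Gamma(z)$. Hence each $z\in Z$ is the sum of a nonempty subset of at most one petal. We can therefore choose $S_Y$ with its petal linearly independent modulo $Z$.

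The union $B$ of the sets $S_Y$ is then independent, and $S_Y\cap X_0=Y$. Contracting $B\setminus X_0$ in $B\cup\{\sigma(S_Y):Y\subseteq X_0\}$ produces every vector of $\spn{X_0}$. So this set of at most $(L+1)2^d$ heavy vectors is not thin, contrary to Lemma~\ref{lem:realize}.
\end{proof}

\subsection{Iterative Compression}\label{sec:compress}

A \emph{$q$-packing} for $(v,\ell)$ is a list of pairwise apart $\ell$-words for $v$ that either has length $q$, or is shorter and cannot be extended. In the second case, every $\ell$-word $x$ for $v$ satisfies $x_I=y_I$ for some word $y$ of the list and some $\emptyset\ne I\subsetneq[\ell]$. The aim of this subsection is the following lemma.

\begin{lemma}\label{lem:packing}
Given $t\in\F^n$, $\ell$ and $q$, a $q$-packing for $(t,\ell)$ can be computed in time $f(\ell,q)(n+m)^{O(d)}$.
\end{lemma}

A \emph{guide} for $(E,t,\ell)$ is a set $R$ of vectors such that, for every $\ell$-word $x$ for $t$, some tree on $[\ell]$ has $x_I\in R$ for all its parts $I$. We first show how to use a guide, by means of representative families in the style of Monien~\cite{Monien}.

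\begin{lemma}\label{lem:query}
Suppose we are given a guide $R$ for $(E,t,\ell)$, prescribed values for some entries, and at most $s$ conditions of the form $x_I\ne z$. In time $f(\ell,s)(|R|+n+m)^{O(1)}$ we can find an $\ell$-word $x$ for $t$ meeting all these requirements, or report that none exists.
\end{lemma}
\begin{proof}
Let $\mathcal W\subseteq E^J$, where $J\subseteq[\ell]$. A subfamily \emph{represents} $\mathcal W$ if any at most $s$ conditions $x_I\ne z$ with $I\subseteq J$ that are met by some member of $\mathcal W$ are met by some member of the subfamily. If $\mathcal W\neq\emptyset$, we find such a subfamily of size $f(\ell,s)$ as follows. Keep any $y\in\mathcal W$, and if $s>0$, recurse with $s-1$ on $\{x\in\mathcal W:x_I\ne y_I\}$ for each $I\subseteq J$. This is correct because, if $y$ violates a condition, one of these families consists of exactly the members that meet it.

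For nonempty $J\subseteq[\ell]$ and $v\in R$, let $\mathcal W(J,v)$ consist of those $x\in E^J$ with sum $v$ that respect the prescribed values and have a tree on $J$ with $x_I\in R$ for every part $I$. We compute representing subfamilies in order of increasing $|J|$. Singletons are immediate. For larger $J$, consider all partitions $J=J'\cup J''$ into nonempty sets and all $v',v''\in R$ with $v'+v''=v$. Combine the members kept for $(J',v')$ with those kept for $(J'',v'')$, and reduce the resulting family as above.

If $(x',x'')$ meets some conditions, then fixing $x''$ turns them into conditions on $x'$. So $x'$ can be replaced by a kept member, and afterwards so can $x''$. Thus the result represents $\mathcal W(J,v)$. Since $R$ is a guide, it remains to inspect the members kept for $([\ell],t)$. If $t\notin R$, there are no words at all.
\end{proof}

\begin{lemma}\label{lem:compress}
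From a guide $R$ for $(E,t,\ell)$, a guide of size at most $f(\ell)m^{d+1}$ can be computed in time $f(\ell)(|R|+n+m^d)^{O(1)}$.
\end{lemma}
\begin{proof}
We generate \emph{states} $(v,p)$ with $1\le p\le\ell$, starting from $(t,\ell)$, and process each state once. With each state we store one \emph{context}, a sequence in $E^{\ell-p}$ with sum $t+v$. The $p$-words for $v$ correspond to the $\ell$-words for $t$ that end in the context. So if $p\ge2$, we can compute a $q^*(\ell)$-packing for $(v,p)$ greedily by Lemma~\ref{lem:query}. We then generate further states.
\begin{itemize}
\item If the packing has length $q^*(\ell)$, generate $(v+e,p-1)$ for each $e\in E$. Extend the context by $e$.
\item Otherwise, generate $(y_I,|I|)$ for each word $y$ of the packing and each $\emptyset\ne I\subsetneq[p]$. Extend the context by the entries of $y$ outside $I$.
\end{itemize}
Let $R'$ consist of $E$ and the vectors of all states. By Lemma~\ref{lem:count}, the first rule applies to at most $f(\ell)m^d$ states, so it generates at most $f(\ell)m^{d+1}$ states. The second rule generates at most $f(\ell)$ states at a time and decreases $p$. The bounds on size and time follow.

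We show by induction on $p$ that, for each state $(v,p)$, every $p$-word $x$ for $v$ has a tree with the sums of all its parts in $R'$. This is clear for $p=1$. Under the first rule, split off one entry of $x$. Under the second, $x_I=y_I$ for some $y$ and $I$, and then $x$ and $y$ also have the same sum on $[p]\setminus I$. Split $x$ into these two pieces. Hence $R'$ is a guide.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:packing}]
We use iterative compression~\cite{RSV}. Let $b_1,\dots,b_r\in E$ be a basis of $\spn E$. Let $E_i$ and $t_i$ be the images of $E$ and $t$ modulo $\spn{b_1,\dots,b_i}$. Each $E_i$ is thin. Since $E_r=\{0\}$, the set $\{0\}$ is a guide for $(E_r,t_r,\ell)$.

Words for $t_{i-1}$ project to words for $t_i$. So the preimage of a guide for $(E_i,t_i,\ell)$ is a guide for $(E_{i-1},t_{i-1},\ell)$ of twice the size. Alternating this step with Lemma~\ref{lem:compress}, we obtain a guide for $(E,t,\ell)$ of size at most $f(\ell)m^{d+1}$. Now build the packing greedily by Lemma~\ref{lem:query}.
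\end{proof}

\subsection{Collecting Closed Subspaces}\label{sec:collect}

We return to the input instance. Let $c$ be the constant of Lemma~\ref{lem:decomp}.

\begin{lemma}\label{lem:collect}
In time $f(k)(n+m)^{O(cd)}$ we can compute a family $\mathcal A$ of subspaces of dimension at most $k$ with the following property. For every minimal solution $F$, there is a thin set $N$ with $F\subseteq N\subseteq\spn F\setminus\{0\}$ such that, for all $X\subseteq N$ with $|X|\le c$, some member of $\mathcal A$ contains $\cl(T\cup X)$.
\end{lemma}
\begin{proof}
Put $J=2^k$ and $L_j=k^j$ for $0\le j\le J$. Define $q_0\ge q_1\ge\dots\ge q_J$ by
\[
q_J=\max\{q^*(L_J),\,q(L_J,2^k)\},\qquad q_{j-1}=2^{\,k+2L_j+L_jq_j2^{L_j}}+1 .
\]
We build sets $E=H_0\subseteq H_1\subseteq\dots\subseteq H_J$, where all vectors of $H_j$ are $(L_j,q_j)$-heavy.

Round $j\ge1$ begins with $H_j=H_{j-1}$ and \emph{visits} $\spn{T\cup X}$ for every $X\subseteq H_{j-1}$ with $|X|\le c$. A visit to a subspace $W$ does nothing if $\dim W>k$. Otherwise it adds $W$ to $\mathcal A$ and treats each nonzero $v\in W$ as follows. Compute a $q_j$-packing for $(v,\ell)$ for each $\ell\le L_j$. If one of them has length $q_j$, add $v$ to $H_j$. If not, let $Z(v)$ be the set of inner sums of all words in these packings, and visit $W+\spn z$ for each $z\in Z(v)\setminus W$. In the latter case $|Z(v)|\le L_jq_j2^{L_j}$, and
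\begin{equation}\label{eq:block}
\text{every word for $v$ of length at most $L_j$ has an inner sum in $Z(v)$.}
\end{equation}
Each set $X$ causes at most $f(k)$ visits, and $|H_j|\le f(k)m^d$ by Lemma~\ref{lem:count}. With Lemma~\ref{lem:packing}, this gives the running time.

Let $F$ be a minimal solution and $U=\spn F$. The sets $N_j=(H_j\cap U)\setminus\{0\}$ are nested and have fewer than $2^k$ vectors. So $N_{j-1}=N_j$ for some $j\in[J]$. Call this set $N$. It contains $F$ and is thin by Lemma~\ref{lem:realize}. Let $X\subseteq N$ with $|X|\le c$. Among the subspaces visited in round $j$ that contain $T\cup X$ and lie in $U$, let $W$ be maximal. It suffices to show that $W$ is closed.

Suppose that $D=\{v_1,\dots,v_p\}\subseteq N$ is a circuit modulo $W$ with $v=\sigma(D)\notin N\cup\{0\}$. Then $D$ is independent, so $p\le k$. Also $v\notin H_j$, so \eqref{eq:block} holds. Each $v_i$ is $(L_{j-1},q_{j-1})$-heavy. By Observation~\ref{obs:avoid} and the choice of $q_{j-1}$, we can choose words $x^1,\dots,x^p$ for $v_1,\dots,v_p$, each of length at most $L_{j-1}$, such that $x^i$ has no inner sum in the span of $U$, $Z(v)$ and the entries of $x^1,\dots,x^{i-1}$.

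The concatenation of these words is a word for $v$ of length at most $L_j$. So it has an inner sum $z\in Z(v)$. This sum uses all or none of the entries of each $x^i$, since otherwise the last partly used word would have a forbidden inner sum. Thus $z$ is the sum of a nonempty proper subset of $D$, and $z\in U\setminus W$. Then $W+\spn z$ was visited, contradicting the maximality of $W$.
\end{proof}

\subsection{Dynamic Programming}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal S$ be the set of linear maps $\alpha:T\to\F^n$ whose image lies in a member of $\mathcal A$. Then $|\mathcal S|\le2^{k^2}|\mathcal A|$. We fill a Boolean table $\mathrm M[\alpha,i]$ for $\alpha\in\mathcal S$ and $i\in[k]$.

\smallskip\noindent\textbf{Basis.} $\mathrm M[\alpha,1]$ is true if and only if $\alpha(T)\subseteq\spn e$ for some $e\in E$.

\smallskip\noindent\textbf{Step.} For $i>1$, $\mathrm M[\alpha,i]$ is true if and only if there are true entries $\mathrm M[\alpha',i']$ and $\mathrm M[\alpha'',i'']$ with $\alpha=\alpha'+\alpha''$ and $i=i'+i''$.

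\smallskip
We accept if $\mathrm M[\iota,i]$ is true for some $i\le k$, where $\iota$ is the inclusion map of $T$. By induction, if $\mathrm M[\alpha,i]$ is true, then $\alpha(T)$ lies in the span of at most $i$ vectors of $E$. So we accept only yes-instances.

Conversely, let $F$ be a minimal solution. Take $N$ from Lemma~\ref{lem:collect} and a tree on $F$ from Lemma~\ref{lem:decomp}. For every part $S$, the restriction $\pi_S|_T$ belongs to $\mathcal S$. By induction along the tree, $\mathrm M[\pi_S|_T,|S|]$ is true. Since $\pi_F|_T=\iota$, we accept. The total time is $f(k)(n+m)^{O(cd)}$.
\end{proof}

\section{Decomposition of Solutions}\label{sec:decomp}

In this section we prove Lemma~\ref{lem:decomp}, and $F,U,N,T$ are as in its statement. For a subspace $W\subseteq U$, let $\cost(W)$ be the least size of a set $X\subseteq N$ with $W\subseteq\cl(T\cup X)$. Cost is monotone and subadditive, and $\cost(\cl(W))=\cost(W)$.

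\subsection{Small Separations}

The \emph{boundary} of $P\subseteq N$ is $\partial P=\spn P\cap\spn{N\setminus P}$. By (P1), if $A$ is closed, then
\begin{equation}\label{eq:spanned}
\spn P\cap A\ \text{ is spanned by vectors of }N.
\end{equation}
In particular, $A$ is spanned by $N\cap A$.

\begin{lemma}\label{lem:boundary}
If $A$ is closed and $P\subseteq N$, then
\[
\cost(\partial P)\le\cost(A)+2\bigl(\dim\partial P-\dim(\partial P\cap A)\bigr).
\]
\end{lemma}
\begin{proof}
Suppose that $\partial P\not\subseteq A$. By induction, it suffices to find $x,y\in N$ such that $A'=\cl(A\cup\{x,y\})$ contains a vector of $\partial P\setminus A$.

Write a vector of $\partial P\setminus A$ as $\sigma(D_1)=\sigma(D_2)$, with $D_1\subseteq P$ and $D_2\subseteq N\setminus P$. Partition $D_1\cup D_2$ into circuits modulo $A$. As $\sigma(D_1)\notin A$, one of them, say $D$, contains some $x\in P$ and some $y\notin P$. Define $A'$ using these two vectors.

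Partition $D$ into circuits modulo $A'$. Two of the pieces are $\{x\}$ and $\{y\}$. No nonempty proper subfamily of the pieces has its total sum in $A$. So their sums are nonzero and distinct, and they form a circuit $D'\subseteq N\cap A'$ modulo $A$ that contains $x$ and $y$. Write $\sigma(D')=a_1+a_2$ with $a_1\in\spn{P\cap A}$ and $a_2\in\spn{(N\setminus P)\cap A}$. The vector
\[
\sigma(D'\cap P)+a_1=\sigma(D'\setminus P)+a_2
\]
lies in $\partial P\cap A'$ and not in $A$.
\end{proof}

\subsection{Finding a Graph}

Large boundaries need a different argument. We first find a quotient with a missing point, using the standard link between bounded VC-dimension and bounded alternation.

\begin{lemma}\label{lem:missing}
There is $w=w(d)\ge3$ with the following property. If $\Sigma$ is a thin subset of a space $K$ with $\dim K\ge w$, then $K$ has a subspace $C$ of codimension three such that some nonzero coset of $C$ is disjoint from $\Sigma$.
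\end{lemma}
\begin{proof}
We need three independent linear functionals that are not all equal to $1$ on any vector of $\Sigma$. If $\Sigma$ does not span $K$, let one of them vanish on $\Sigma$. Otherwise, use coordinates with respect to an ordered basis contained in $\Sigma$.

Choose $s\geq d$ with $\binom{s-1}3>\kappa s^2\binom{2d}3$. The projection of $\Sigma$ to any set of coordinates is thin. In particular, on every $d$ coordinates some pattern in $\F^d$ is missing. If $w$ is large, Ramsey's theorem gives $s$ coordinates such that one pattern is missing on every $d$ of them. Project to these $s$ coordinates. By Proposition~\ref{prop:growth}, at most $\kappa s^2$ vectors remain. Each of them has $x_i+x_{i+1}=1$ for fewer than $2d$ indices $i$, since otherwise it would contain every pattern of length $d$ as a subsequence. By the choice of $s$, some three of the $s-1$ functionals $x_i+x_{i+1}$ are as required.
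\end{proof}

\begin{lemma}\label{lem:full}
Let $P$ have a single component modulo a subspace $Y$, and let $\gamma$ be a linear map on $Y$ with $\dim\gamma(\spn P\cap Y)\le2$. Then every nonzero vector of $\gamma(\spn P\cap Y)$ equals $\gamma(\sigma(D))$ for some circuit $D\subseteq P$ modulo $Y$.
\end{lemma}
\begin{proof}
It suffices to prove the following. If $Q$ is a connected binary matroid and $\lambda$ is a linear map of rank at most two on its cycle space, then every nonzero value of $\lambda$ is attained on a circuit. For rank at most one, this holds because circuits span the cycle space. For rank two we use induction on $|E(Q)|$.

If $\lambda$ is injective, then $Q$ has exactly three nonempty cycles. They are all circuits, for otherwise two of them would be disjoint and $Q$ would be disconnected. If $\lambda$ is not injective, choose an element $e$ of a cycle in its kernel. By Tutte's theorem (see~\cite[Section~4.3]{Oxley}), $Q\setminus e$ or $Q/e$ is connected. On the cycles of $Q\setminus e$, the map $\lambda$ still has rank two. As $e$ is not a loop, $D\mapsto D\setminus\{e\}$ is an isomorphism between the cycle spaces of $Q$ and $Q/e$, and circuits of $Q/e$ lift to circuits of $Q$. In either case induction applies.
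\end{proof}

It is a known consequence of Seymour's work that a modular $M(K_4)$ forces a sufficiently connected binary matroid to be graphic. We need a version that keeps track of the small separations.

\begin{lemma}\label{lem:graph}
Let $P$ be a set of vectors, and let $C\subseteq K\subseteq\spn P$ be subspaces with $\dim(K/C)=3$. Suppose that some nonzero coset $z\in K/C$ contains no sum of a circuit $D\subseteq P$ modulo $K$. Then there are a subspace $Y$ with $K\subseteq Y\subseteq\spn P$, a simple $3$-connected graph $G$, and a linear surjection $\gamma:Y\to\Ev(V(G))$ with kernel $C$, such that:
\begin{enumerate}
\item $\gamma(K)=\Ev(B)$ for a clique $B$ of size four;
\item for each component $P_i$ of $P$ modulo $Y$, the space $Y_i=\spn{P_i}\cap Y$ satisfies $\gamma(Y_i)=\Ev(B_i)$ for a clique $B_i$ of size $0$, $2$ or $3$;
\item every edge of $G$ lies within $B$ or within some $B_i$.
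\end{enumerate}
\end{lemma}
\begin{proof}
A bar denotes the image modulo $C$. Call a subspace $Y$ between $K$ and $\spn P$ \emph{admissible} if $\dim\overline{Y_i}\le2$ for every component $P_i$ of $P$ modulo $Y$. The space $\spn P$ is admissible. Let $Y$ be a minimal admissible subspace, and put
\[
N^\circ=\bigl(\overline K\setminus\{0,z\}\bigr)\cup\bigcup_i\bigl(\overline{Y_i}\setminus\{0\}\bigr).
\]
This set spans $\overline Y$ by (P2). The six vectors of $\overline K\setminus\{0,z\}$ represent $M(K_4)$.

\smallskip\emph{(a) No circuit $D^\circ\subseteq N^\circ$ modulo $\overline K$ has sum $z$.}
Take a smallest counterexample. If two of its vectors lay in the same $\overline{Y_i}$, replacing them by their sum would give a smaller one. So, by Lemma~\ref{lem:full}, the vectors of $D^\circ$ are the images of the sums of circuits modulo $Y$ in distinct components. By (P3), the union of these circuits is a circuit modulo $K$. Its sum lies in $z$, a contradiction.

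\smallskip\emph{(b) If $(N_1,N_2)$ is a partition of $N^\circ$ with $\dim(\spn{N_1}\cap\spn{N_2})\le2$, then $N_1$ or $N_2$ spans $\overline Y$.}
Let $Y^1,Y^2\subseteq Y$ be the preimages of the two spans. Each $Y_i$ lies in $Y^1$ or in $Y^2$, because $\dim\overline{Y_i}\le2$. In a partition of the edges of $K_4$ into two classes, one class contains a spanning tree. So we may assume that $K\subseteq Y^1$.

If $Y_i\subseteq Y^1$, then by (P2) a circuit modulo $Y^1$ that meets $P_i$ lies in $P_i$. Hence each component $P'$ of $P$ modulo $Y^1$ either lies in such a $P_i$, or lies in the union of the remaining ones. Accordingly, $\spn{P'}\cap Y^1$ lies in $Y_i$ or in $Y^1\cap Y^2$. Thus $Y^1$ is admissible, and $Y^1=Y$.

\smallskip
By (b), if the spans of the two sides of a partition of $N^\circ$ meet in dimension $j\le2$, then one side has at most $2^j-1$ vectors. So the matroid of $N^\circ$ is $3$-connected and internally $4$-connected. Choose a basis $e_1,e_2,e_3$ of $\overline K$ with sum $z$. No circuit of $N^\circ$ contains all three, since its other vectors would contradict (a). By Proposition~\ref{prop:triples}, either $N^\circ$ is graphic or $\{e_1,e_2,e_3\}$ is a cocircuit. In the latter case, (b) applied to this cocircuit and its complement gives $Y=K$. Then $N^\circ$ represents $M(K_4)$, as $z\notin N^\circ$ by (a).

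Thus $N^\circ$ represents the cycle matroid of a simple $3$-connected graph $G$. Binary representations are unique, so some isomorphism $\overline Y\to\Ev(V(G))$ maps $N^\circ$ onto $E(G)$. This defines $\gamma$. The six vectors of $\overline K\setminus\{0,z\}$ become the edges of a $K_4$, and each $\overline{Y_i}\setminus\{0\}$ becomes the empty set, an edge or a triangle.
\end{proof}

\subsection{The Recursion}

Fix $w$ from Lemma~\ref{lem:missing} and $h\ge2$ with $2^{h-w-1}>\kappa h^2$. Let $\Theta$ consist of $h$ disjoint $6$-cycles, with opposite vertices $a_l,b_l$ on the $l$th one, together with the edges $b_la_{l+1}$ (indices modulo $h$). Let $\omega$ be the treewidth bound that Proposition~\ref{prop:grid} gives for $\Theta$, and put
\[
c=(4w+2)(3\omega+4).
\]
A tree on a subset of $F$ is \emph{cheap} if $\cost(\pi_S(T))\le c$ for all its parts $S$.

For a closed subspace $A$ and $P\subseteq N\setminus A$, write $A_P=\spn P\cap A$. By~\eqref{eq:spanned}, this space is spanned by vectors of $N\setminus P$, so $A_P=\partial P\cap A$.

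\begin{definition}
Let $A$ be closed with $\cost(A)\le2w$, let $P\subseteq N\setminus A$, and let $\emptyset\ne S\subseteq F\cap P$. The triple $(A,P,S)$ is a \emph{configuration} if:
\begin{itemize}
\item[(C1)] $\pi_S(T)\subseteq\partial P$;
\item[(C2)] $\dim(\partial P/A_P)\le w+1$;
\item[(C3)] some injective linear map $\rho:\partial P\to U$ is the identity on $A_P$ and satisfies $\rho(\sigma(D))\in N\cup\{0\}$ for every circuit $D\subseteq P$ modulo $\partial P$.
\end{itemize}
\end{definition}

By Lemma~\ref{lem:boundary}, condition (C2) implies $\cost(\partial P)\le4w+2$.

\begin{lemma}\label{lem:restart}
Let $P\subseteq N$ and $\emptyset\ne S\subseteq F\cap P$. Let $A'$ be a closed subspace of cost at most $2w$ that contains $\partial P$ and $\pi_S(T)$. Put $P'=P\setminus A'$ and $S'=S\setminus A'$. If $S'\neq\emptyset$, then $(A',P',S')$ is a configuration. If $S'$ is empty or has a cheap tree, then $S$ has a cheap tree.
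\end{lemma}
\begin{proof}
Write $u\in\partial P'$ as $u_1+u_2$, with $u_1\in\spn{P\cap A'}$ and $u_2\in\spn{N\setminus P}$. Then $u_2\in\partial P$, so $u\in A'$. Thus $\partial P'=\spn{P'}\cap A'$. This gives (C2), and also (C3) with $\rho$ the identity. Whenever $S'\subseteq S''\subseteq S$, we have $\pi_{S''}(T)\subseteq\pi_S(T)+\spn{S\cap A'}\subseteq A'$. This gives (C1). It also shows that adding the vectors of $S\setminus S'$ one at a time above a cheap tree on $S'$ yields a cheap tree on $S$.
\end{proof}

Apply Lemma~\ref{lem:restart} with $P=N$, $S=F$ and $A'=\cl(T)$. We see that Lemma~\ref{lem:decomp} reduces to the following statement.

\begin{lemma}\label{lem:config}
For every configuration $(A,P,S)$, there is a cheap tree on $S$.
\end{lemma}

We prove this by induction on $|P|$, in two cases.

\subsection{Small Boundaries}

Suppose that $\dim\partial P<w$. Choose $x\in S$ and put $A'=\cl(\partial P\cup\{x\})$. Lemma~\ref{lem:boundary}, applied with the closed subspace $\{0\}$, gives $\cost(A')\le2(w-1)+1$. Since $x\notin P\setminus A'$, Lemma~\ref{lem:restart} and induction give a cheap tree on $S$. The old subspace $A$ is discarded here, so costs do not accumulate.

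\subsection{Large Boundaries}

Suppose that $\dim\partial P\ge w$, and put $\mu=\dim(\partial P/A_P)$. Let $\Sigma\subseteq\partial P$ consist of $N\cap A_P$ and the sums of all circuits $D\subseteq P$ modulo $\partial P$. By (C3), $\Sigma$ is thin. By~\eqref{eq:spanned}, so is its image in $\partial P/A_P$.

Apply Lemma~\ref{lem:missing} to this image if $\mu\ge w$, and to $\Sigma$ otherwise. We obtain a subspace $C\subseteq\partial P$ of codimension three with a nonzero coset disjoint from $\Sigma$, and $A_P\subseteq C$ if $\mu\ge w$. Now apply Lemma~\ref{lem:graph} with $K=\partial P$, and fix the resulting $Y,G,\gamma,B,P_i,Y_i,B_i$. Note that $\partial P=\gamma^{-1}(\Ev(B))$.

\paragraph{Linking to the boundary.}
Fix $i$. By Menger's theorem, $G$ has disjoint paths $Q_v$, for $v\in B_i$, from $v$ to a vertex $b(v)\in B$. Choose them with minimum total length. Then each path is induced, meets $B_i$ only in its first vertex, and meets $B$ only in its last. Hence each edge $e$ of these paths lies within some $B_j$ with $j\ne i$, and no two of these edges lie within the same $B_j$. By Lemma~\ref{lem:full}, we can choose a circuit $D_e\subseteq P_j$ modulo $Y$ with $\gamma(\sigma(D_e))=e$.

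Let $D\subseteq P_i$ be a circuit modulo $Y$ with $\sigma(D)\notin\partial P$. Then $\gamma(\sigma(D))$ is an edge $\{v,v'\}\subseteq B_i$ that does not lie within $B$. Together with $Q_v$ and $Q_{v'}$, it forms a path that meets $B$ exactly in its two ends. By (P3),
\begin{equation}\label{eq:star}
D^*=D\cup\bigcup\{D_e: e\in E(Q_v)\cup E(Q_{v'})\}\quad\text{is a circuit modulo }\partial P,
\end{equation}
and $\gamma(\sigma(D^*))=\{b(v),b(v')\}$.

\begin{claim}\label{cl:pieces}
For every $i$, we have $P_i\ne P$ and $\partial P_i=Y_i$, and \textup{(C2)} and \textup{(C3)} hold for $A$ and $P_i$.
\end{claim}
\begin{proof}
If $P_i=P$, then $Y_i=Y$, which contradicts $\dim\gamma(Y_i)\le2$.

Let $u\in\partial P_i$, and write $u=u_1+u_2$ with $u_1\in\spn{P\setminus P_i}$ and $u_2\in\spn{N\setminus P}$. Then $u+u_1=u_2\in\partial P\subseteq Y$, so $u\in Y_i$ by (P2). Conversely, the $3$-connected graph $G$ stays connected when the edges within $B_i$ are deleted, so the other edges span $\Ev(V(G))$. Hence $Y=\partial P+\sum_{j\ne i}Y_j\subseteq\spn{N\setminus P_i}$. Thus $\partial P_i=Y_i$.

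Since $A_{P_i}=Y_i\cap A_P$, we have
\[
\dim(Y_i/A_{P_i})=\dim\bigl((Y_i+A_P)/A_P\bigr)\le2+\dim\bigl((C+A_P)/A_P\bigr).
\]
If $\mu\ge w$, the right side is $\mu-1\le w$. Otherwise it is at most $\mu+2\le w+1$. This proves (C2).

For (C3), define a linear map on $Y_i$ by
\[
\tau(u)=u+\sum_{v\in\gamma(u)}\ \sum_{e\in E(Q_v)}\sigma(D_e).
\]
Then $\gamma(\tau(u))=\{b(v):v\in\gamma(u)\}$, so $\tau(u)\in\partial P$. If $\tau(u)=0$, then $\gamma(u)=\emptyset$ and $u=\tau(u)=0$, so $\tau$ is injective. It is the identity on $Y_i\cap\partial P\supseteq A_{P_i}$, because $Q_v$ has no edges when $v\in B$.

Let $D\subseteq P_i$ be a circuit modulo $Y_i$, or equivalently modulo $Y$. If $\sigma(D)\in\partial P$, then $D$ is a circuit modulo $\partial P$ and $\tau(\sigma(D))=\sigma(D)$. Otherwise $\tau(\sigma(D))=\sigma(D^*)$, with $D^*$ as in~\eqref{eq:star}. So $\rho\circ\tau$ satisfies (C3).
\end{proof}

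\paragraph{The cost of a vertex.}
Next we show that each vertex of $G$ can be specified at constant cost.

\begin{claim}\label{cl:vertex}
If $v\in B_i\setminus B$, then $\gamma^{-1}(\Ev(B\cup\{v\}))\subseteq\cl(\partial P\cup\partial P_i)$.
\end{claim}
\begin{proof}
Put $A'=\cl(\partial P\cup\partial P_i)$. Let $G'$ be the spanning subgraph of $G$ whose edges are those in $\gamma(A'\cap Y)$. Let $R$ be the vertex set of the component of $G'$ that contains $v$, so $B_i\subseteq R$. If $R$ contains some $b\in B$, then $\{v,b\}\in\gamma(A'\cap Y)$, and the claim follows from $\partial P\subseteq A'$. Suppose therefore that $R\cap B=\emptyset$.

By Lemma~\ref{lem:full}, there is a circuit $D\subseteq P_i$ modulo $Y$ with $\gamma(\sigma(D))=\{v,v'\}$ for some $v'\in B_i\setminus\{v\}$. Take $D^*$ from~\eqref{eq:star}. The sets $D$ and $D^*\setminus D$ are nonempty and have their sums in $A'$. Partition both into circuits modulo $A'$, and let $y_1,\dots,y_p$ be the sums of all the pieces. Write $y_I=\sum_{l\in I}y_l$. We have $p\ge2$, and
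\begin{equation}\label{eq:min}
y_I\notin\partial P\quad\text{whenever }\emptyset\ne I\subsetneq[p].
\end{equation}
As $A'$ is closed, each $y_l$ lies in $N\cap A'$. It also lies in $\spn P\setminus\partial P$, so $y_l\in P$.

For each $j$, the nonzero vectors of $\gamma(A'\cap Y_j)$ are edges of $G'$ within $B_j$, and so they lie in one component of $G'$. Let $I_R$ be the set of indices $l$ such that $y_l\in P_j$ for some $j$ for which $\gamma(A'\cap Y_j)$ contains an edge within $R$. If $y_I\in Y$, then by (P2) the terms of $y_I$ in $P_j$ have their sum in $A'\cap Y_j$. Consequently,
\[
y_{I\cap I_R}\in Y\qquad\text{and}\qquad\gamma(y_{I\cap I_R})=\gamma(y_I)\cap R .
\]
Taking for $I$ the pieces of $D$, the right side is $\{v,v'\}$, so $I_R\ne\emptyset$. Taking $I=[p]$, we get $\gamma(y_{I_R})=\{b(v),b(v')\}\cap R=\emptyset$. So $I_R\ne[p]$ and $y_{I_R}\in C\subseteq\partial P$. This contradicts~\eqref{eq:min}.
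\end{proof}

Every vertex outside $B$ lies in some $B_i$, and $\cost(\partial P_i)\le4w+2$ by Claim~\ref{cl:pieces} and Lemma~\ref{lem:boundary}. Hence, for every $Z\subseteq V(G)\setminus B$,
\begin{equation}\label{eq:cost}
\cost\bigl(\gamma^{-1}(\Ev(B\cup Z))\bigr)\le(4w+2)(1+|Z|).
\end{equation}

\paragraph{Bounding the treewidth.}
Let $S_1,\dots,S_r$ be the components of $S$ modulo $Y$. Each $S_j$ lies in some $P_i$. By (C1) and (P2),
\[
\pi_{S_j}(T)\subseteq\spn{S_j}\cap Y\subseteq Y_i=\partial P_i .
\]
So $(A,P_i,S_j)$ is a configuration by Claim~\ref{cl:pieces}, and by induction $S_j$ has a cheap tree. It remains to join these trees.

We have $\gamma(\spn{S_j}\cap Y)=\Ev(B'_j)$ for a set $B'_j\subseteq B_i$ of size $0$, $2$ or $3$. Let $H$ be the bipartite graph with sides $[r]$ and $V(G)\setminus B$ in which $j$ is adjacent to the vertices of $B'_j\setminus B$.

\begin{claim}\label{cl:tw}
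The treewidth of $H$ is at most $\omega$.
\end{claim}
\begin{proof}
By Lemma~\ref{lem:full}, for each $j$ and each pair $e\subseteq B'_j$ we can fix a circuit $D_{j,e}\subseteq S_j$ modulo $Y$ with $\gamma(\sigma(D_{j,e}))=e$. Given a cycle of $H$, take the union of the sets $D_{j,e}$, where $j\in[r]$ is on the cycle and $e$ is the pair of its neighbors there. If the cycle has length at least six, these pairs form a cycle of $G-B$. By (P3), the union is then a circuit modulo $\partial P$.

Suppose that $H$ contains a subdivision of $\Theta$. In the $l$th subdivided $6$-cycle, mark one of the two paths from $a_l$ to $b_l$. It has an internal node $j\in[r]$. Choose $x_l\in D_{j,e}$, where $e$ is the pair of neighbors of $j$ on the path. For each $I\subseteq[h]$, some cycle runs around the whole subdivision and uses the marked path exactly for $l\in I$. It gives a circuit $D_I\subseteq S$ modulo $\partial P$ that contains $x_l$ if and only if $l\in I$.

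The linear map $u\mapsto\rho(u)+u$ vanishes on $A_P$, so it takes at most $2^{w+1}$ values. It therefore has the same value $u_0$ at $\sigma(D_I)$ for at least $2^{h-w-1}>\kappa h^2$ sets $I$. By (C3), the corresponding vectors $\sigma(D_I)+u_0$ lie in $N\cup\{0\}$. They have distinct images under $\pi_{\{x_1,\dots,x_h\}}$. But the image of $N\cup\{0\}$ under this map is thin, because $F\subseteq N$. This contradicts Proposition~\ref{prop:growth}.
\end{proof}

\paragraph{Joining the trees.}
Take a rooted tree decomposition of $H$ of width at most $\omega$. By duplicating bags, we may assume that each node has at most two children, and that each $j\in[r]$ is assigned its own leaf whose bag contains $j$. Delete the subtrees with no assigned leaf and suppress the nodes with one child. Then replace the leaf of each $j$ by a cheap tree on $S_j$. This gives a tree on $S$.

A new part has the form $S_J=\bigcup_{j\in J}S_j$, where $J$ is the set of indices assigned below some node of the decomposition. Let $Z$ be the set of vertices of $V(G)\setminus B$ with neighbors in $H$ in both $J$ and $[r]\setminus J$. Each vertex of $Z$ is in the bag of that node or has a neighbor in it. Since the nodes in $[r]$ have degree at most three, $|Z|\le3(\omega+1)$.

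Let $t\in T$. The set $\gamma(\pi_{S_J}(t))$ lies in $\bigcup_{j\in J}B'_j$. It equals $\gamma(\pi_S(t))+\gamma(\pi_{S\setminus S_J}(t))$, so it also lies in $B\cup\bigcup_{j\notin J}B'_j$. Hence it lies in $B\cup Z$. By~\eqref{eq:cost},
\[
\cost(\pi_{S_J}(T))\le(4w+2)(3\omega+4)=c .
\]
The tree is cheap. This proves Lemma~\ref{lem:config}, and with it Lemma~\ref{lem:decomp} and Theorem~\ref{thm:main}.\qed

\section{Girth in Randomized Polynomial Time}\label{sec:girth}

In this section we prove Theorem~\ref{thm:girth}. We use the following form of Haussler's packing lemma.

\begin{proposition}[\cite{Haussler}; see {\cite[Section~5.3]{Matousek}}]\label{prop:haussler}
Let $\mathcal B$ be a family of subsets of a nonempty set $B$ with at most $\kappa s^2$ distinct intersections with any $s$-subset of $B$, for all $s\ge1$. Let $1\le\delta\le|B|$. If distinct members of $\mathcal B$ have symmetric difference of size at least $\delta$, then $|\mathcal B|=O_\kappa((|B|/\delta)^2)$.
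\end{proposition}

The idea of combining this lemma with the Growth Rate Theorem, on the fundamental circuits of a basis, is due to Davies, Hatzel, Knauer, McCarty and Ueckerdt~\cite{DHKMU}. We apply it to unions of a few short circuits.

\begin{lemma}\label{lem:circuits}
There is $a=a(d)$ with the following property. Let $M$ be a binary matroid with at most $m$ elements, where $m\ge2$, and with no $\PG(d-1,2)$ minor. If every circuit of $M$ has size at least $g$, then at most $m^a$ circuits have size at most $2g$.
\end{lemma}
\begin{proof}
For $g\le3$ the bound $m^6$ is trivial, so let $g\ge4$. Let $\mathcal C$ be the family of circuits of size at most $2g$. Suppose that $j\geq1$ members of $\mathcal C$ are such that each of the $2^j-1$ nonzero membership patterns is realized by an element. Let $X$ be their union, so $|X|\le2gj$. Let $B$ be a basis of $X$, and put $\nu=|X\setminus B|$.

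Each $e\in X\setminus B$ is the sum of a set $B_e\subseteq B$. For $e\ne e'$, the set $(B_e\mathbin\triangle B_{e'})\cup\{e,e'\}$ is dependent, so $|B_e\mathbin\triangle B_{e'}|\ge g-2\ge g/2$. Contracting all but $s$ elements of $B$ and using Proposition~\ref{prop:growth}, we see that the sets $B_e$ have at most $\kappa s^2$ intersections with any $s$-subset. Proposition~\ref{prop:haussler} gives $\nu=O(j^2)$, where constants depend only on $d$.

The dual of $M|X$ has rank $\nu$ and is represented by a matrix whose rows are a basis of the cycle space of $M|X$. Elements with different membership patterns have different columns. This dual has no $\PG(d-1,2)^*$ minor, so it excludes a projective geometry of rank depending only on $d$. By Proposition~\ref{prop:growth},
\[
2^j-1=O(\nu^2)=O(j^4).
\]
Hence $j<j_0$ for some $j_0=j_0(d)$.

We finish with the usual duality for VC-dimension~\cite{Assouad}. If $\mathcal C$ shattered a set of size $2^{j_0}$, we could index that set by $\{0,1\}^{j_0}$ and choose $j_0$ circuits realizing every pattern. So $\mathcal C$ has VC-dimension less than $2^{j_0}$. The Sauer--Shelah lemma~\cite{Sauer} gives $|\mathcal C|\le\sum_{i<2^{j_0}}\binom mi\le m^{2^{j_0}}$.
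\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:girth}]
Choose $d$ with $\PG(d-1,2)\notin\mathcal M$, and let $M$ have $m\ge2$ elements. We use random deletion as in~\cite{CCZ}, and analyze it by repeatedly doubling the girth, as in~\cite{FGT}. A \emph{trial} with parameter $g\in[m]$ keeps each element independently with probability $(2m^a)^{-4/g}$, and returns any circuit in the kept set if there is one.

Let $C$ be a shortest circuit, let $e\in C$, and consider a trial with $g=|C|$. All of $C$ is kept with probability $(2m^a)^{-4}$. Condition on this event. Every other circuit $D$ has $|D\mathbin\triangle C|\ge|C|$, and so $|D\setminus C|\ge|D|/2$.

View the trial as a sequence of independent rounds $i=0,1,\dots$, where an element outside $C$ survives round $i$ with probability $p_i=(2m^a)^{-2^{1-i}/g}$. Suppose that, before round $i$, the surviving elements other than $e$ contain no circuit of size less than $2^ig$. This holds for $i=0$. By Lemma~\ref{lem:circuits}, they contain at most $m^a$ circuits of size less than $2^{i+1}g$. Each of these survives round $i$ with probability at most $p_i^{2^{i-1}g}=1/(2m^a)$. So with probability at least $1/2$, the supposition holds for $i+1$.

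After $\lfloor\log_2m\rfloor+1$ successful rounds, the surviving elements other than $e$ are independent, and $C$ is the only surviving circuit. Thus the trial returns $C$ with probability at least $(2m^a)^{-4}/(2m)$. We run $2m(2m^a)^4$ trials for each $g\in[m]$ and output the shortest circuit found.
\end{proof}

\section{Conclusion}

We have shown that, among minor-closed classes of binary matroids, excluding any one matroid makes \SC{} fixed-parameter tractable and makes girth computable in randomized polynomial time.

Theorem~\ref{thm:main} extends the range of the algorithms of~\cite{FGLSZ} but does not improve their running times. Our function of $k$ is a tower of exponentials, and for duals of perturbed graphic matroids our exponent depends on $r$, whereas theirs does not. Can $f_d(k)$ be reduced to $2^{k^{O(1)}}$?

We close with two further questions. First, can Theorem~\ref{thm:girth} be derandomized? Second, does Theorem~\ref{thm:main} hold over every finite field of characteristic $p$, for matroids with no $\PG(d-1,p)$ minor? Our proof uses the binary field in (P1) and in Proposition~\ref{prop:triples}.

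\end{document}
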